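\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb C}
\newcommand{\br}{\mathbb R}
\newcommand{\bb}{\mathbb B}
\newcommand{\bp}{\mathbb P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
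\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rigidity and flexibility of complex hyperbolic lattices]
{Local rigidity and flexibility of complex hyperbolic lattices in semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a uniform lattice of $SU(n,1)$, $n\ge2$, to be locally rigid in a semisimple Lie group. It extends the positivity criterion of Kim and Zhang, and gives rigidity in groups such as $G_{2(2)}$ where positivity fails. We use it to construct Zariski dense deformations of a uniform lattice of $SU(2,1)$ in $F_{4(-20)}$ and in $SO(4,4)$. The first example answers a question of Kim and Zhang in the negative.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a uniform lattice in $L=SU(n,1)$, $n\ge2$. By Weil's theorem \cite{Weil} it cannot be deformed inside $L$. Now let $G$ be a real semisimple algebraic group and $\rho:L\to G$ a nontrivial homomorphism. Multiplying $\rho|_\Gamma$ by homomorphisms $\chi$ from $\Gamma$ to the centralizer $Z_G(L)$ gives some obvious deformations. We call $\rho|_\Gamma$ \emph{locally rigid} if there are no others, that is, if every homomorphism close to it has the form $g(\rho\chi)g^{-1}$ with $g$ close to the identity.

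Goldman and Millson \cite{GM1} proved local rigidity in $SU(n+1,1)$. Kim, Klingler and Pansu \cite{KKP} treated $Sp(n,1)$, $SU(2n,2)$ and $SO(4n,4)$. Klingler \cite{Kl} found general criteria, which require an element centralizing $L$, or its maximal compact subgroup, and having a positivity property. Kim and Zhang \cite{KZ} gave an elementary form of the first of these criteria and applied it to four families of classical Hermitian groups. For maximal representations in Hermitian groups there are global rigidity theorems \cite{Po,KM,CM}. Kim and Zhang observed that positivity fails for $SU(2,1)\subset F_{4(-20)}$, and asked whether local rigidity holds there \cite[Remark 4.4]{KZ}.

This paper has two aims. The first is to replace positivity by a condition which is necessary and sufficient. The main additional ingredient is that the $(2,0)$-part of the second order obstruction must vanish at every point, and not only in cohomology. The second aim is to apply this condition in both directions. We obtain new rigid cases, and we find that the answer for $F_{4(-20)}$ is no.

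We need some notation. Choose compatible Cartan decompositions $\fl=\fm+\fq$ and $\fg=\fk+\fp$, with maximal compact subgroups $M$ and $K$. Let $B$ be the Killing form of $\fg$ and $\fz$ the centralizer of $\fl$ in $\fg$. Write $V=\bc^{n,1}=V_1+\bc e_{n+1}$ with $V_1=\bc^n$, and denote duals by a prime. For $m\ge0$ let $S^mV'\otimes A_m$ be the isotypic component of $S^mV'$ in $\fg^\bc$, and put
\[
W_m=S^mV_1'\otimes A_m,\qquad W=\sum_{m\ge0}W_m .
\]
Thus $W_0=\fz^\bc$. Let $X=\Gamma\backslash L/M$, with K\"ahler form $\omega$ and holomorphic cotangent bundle $\Omega$, and let $\cL$ be the dual of the tautological line bundle. Put
\[
\cH_m=H^0(X,S^{m+1}\Omega\otimes\cL^m)\otimes A_m,\qquad \cH=\sum_{m\ge0}\cH_m .
\]
The elements of $\cH$ are closed $\fg^\bc$-valued $(1,0)$-forms, and $\phi\mapsto\phi+\bar\phi$ identifies $\cH$ with $H^1(\Gamma,\fg)$; see \S\ref{s:coh}.

\begin{thm}\label{main}
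Let $\phi\in\cH$. The class of $\phi+\bar\phi$ is tangent to an analytic curve in $\Hom(\Gamma,G)$ through $\rho|_\Gamma$ if and only if
\begin{enumerate}[label=\textup{(\alph*)}]
\item $[\phi,\phi]=0$ at every point;
\item $\int_XB(Z,[\phi,\bar\phi])\wedge\omega^{n-1}=0$ for all $Z\in\fz$;
\item the $\fp$-component of $[\phi,\bar\phi]$ is exact.
\end{enumerate}
Condition \textup{(c)} is automatic if $W\subset\fk^\bc$ or $W\subset\fp^\bc$. The homomorphism $\rho|_\Gamma$ is locally rigid if and only if all solutions of \textup{(a)--(c)} lie in $\cH_0$.
\end{thm}

From this we derive a criterion which does not mention $\Gamma$. For $Z\in\fz$ consider the Hermitian form
\[
h_Z(Y)=iB(Z,[Y,\bar Y]),\qquad Y\in W .
\]
It is $M$-invariant, so its null space has the form $\sum_mS^mV_1'\otimes N_m$ with $N_m\subset A_m$. We view an element of $\sum_mS^{m+1}V_1'\otimes A_m$ as a linear map $V_1\to W$.

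\begin{thm}\label{alg}
Suppose that $h_Z\ge0$ on $W$ for some $Z\in\fz$, possibly zero. Suppose also that the spaces $N_m$, $m\ge1$, have bases with the following property: if $\xi\in\sum_{m\ge0}S^{m+1}V_1'\otimes N_m$ has abelian image, then each coordinate of $\xi$ in $S^{m+1}V_1'$, $m\ge1$, is a power of a linear form. Then $\rho|_\Gamma$ is locally rigid.

If $Z_G(L)$ is compact or $b_1(\Gamma)=0$, it is enough that some $h_Z$ be positive definite on $\sum_{m\ge1}W_m$.
\end{thm}

The last assertion is \cite[Theorem 1.1]{KZ}. There it is stated with no assumption on $Z_G(L)$ or $b_1(\Gamma)$, but some assumption is needed to control the term $m=0$. Proposition \ref{su82} gives a lattice in $SU(2,1)\subset SU(8,2)$ for which positivity holds and local rigidity, as defined above, fails.

\begin{thm}\label{rigid}
The homomorphism $\rho|_\Gamma$ is locally rigid in the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
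\item $G$ is any group of Hermitian type, $L/M\to G/K$ is holomorphic, and $Z_G(L)$ is compact or $b_1(\Gamma)=0$;
\item $n=2$, $G=G_{2(2)}$ or $G_2(\bc)$, and $L$ is the subgroup given by the long roots;
\item $n\ge3$, $G=SO(2n+3,\bc)$, and $L$ acts on $\bc^{2n+3}$ as on $V+V'+\bc$.
\end{enumerate}
\end{thm}

Case (i) uses positivity alone, with a uniform choice of $Z$. It includes the exceptional Hermitian groups. For arbitrary $\Gamma$ it contains all the cases of \cite[Theorem 1.2]{KZ} except the diagonal embeddings $L\to SU(nq_0,q_0)\subset SU(p,q)$ with both $p>nq_0$ and $q>q_0$; the counterexample just mentioned is of this type. In cases (ii) and (iii) no form $h_Z$ is definite on $W_1$.

Our principal application of Theorem \ref{main} goes in the other direction.

\begin{thm}\label{flex}
There is a torsion free uniform lattice $\Gamma\subset SU(2,1)$ with the following property. Let $\rho$ be the natural homomorphism into $G=F_{4(-20)}$, or the adjoint representation into $G=SO(4,4)$. Then there is an analytic curve $\rho_t\in\Hom(\Gamma,G)$ with $\rho_0=\rho|_\Gamma$ such that $\rho_t$ is discrete, faithful and Zariski dense for all small $t\ne0$.
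\end{thm}

We know of no earlier example in which $\rho|_\Gamma$ deforms to a Zariski dense representation in a simple group larger than $L$. By a theorem of Beyrer and Kassel \cite{BK}, the whole connected component of $\rho|_\Gamma$ in $\Hom(\Gamma,SO(4,4))$ consists of discrete and faithful representations. So we obtain a higher dimensional higher rank Teichm\"uller space, containing Zariski dense representations, for a complex hyperbolic surface.

The lattice is a finite index subgroup of a Deligne--Mostow lattice \cite{DM}. Both deformations come from a single explicit quartic differential on $\bp^2$, given in \eqref{Q}. Theorem \ref{main} rests on the Eichler--Shimura isomorphism of \cite{Kl,KZ0} and on the deformation theory of Goldman and Millson \cite{GM2}. The use of the Hodge--Riemann relations in its proof is an infinitesimal form of the Bogomolov--L\"ubke argument by which flat connections are obtained from Higgs bundles \cite{Si}.

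\section{Preliminaries}

The ball $\bb=L/M$ is the set of negative lines $\bc(z,1)\subset V$. Its canonical bundle is $\cL^{-(n+1)}$. We regard elements of $V'$ as affine functions of $z$. Let $\cF\subset\bb\times V'$ be the holomorphic subbundle whose fibre at $z$ consists of the functions vanishing at $z$. Its fibre at the origin is $V_1'$, and $k\mapsto dk$ gives an equivariant isomorphism $\cF\cong\Omega\otimes\cL$. Hence
\[
S^{m+1}\Omega\otimes\cL^m\subset\Omega\otimes S^m\cF\subset\Omega\otimes S^mV' .
\]
The element $T_0=\frac{i}{n+1}\diag(1,\dots,1,-n)\in\fm$ acts by $\pm i$ on the summands of $\fq^\bc=\fq^++\fq^-$, and by $-im/(n+1)$ on $S^mV_1'$. The space $S^mV_1'$ is annihilated by $\fq^-$, and none of its nonzero vectors is annihilated by $(\fq^+)^m$.

For a finite dimensional representation $E$ of $L$, let $A^k(E)$ be the space of $\Gamma$-equivariant $E$-valued $k$-forms on $\bb$. These spaces compute $H^*(\Gamma,E)$, also when $\Gamma$ has torsion. We identify $\bb\times E$ with $L\times_ME$. An $M$-invariant inner product on $E$ for which $\fq$ is self-adjoint then gives a metric on this bundle. In the same way the Cartan involution $\sigma$ of $\fg$ acts pointwise on $A^k(\fg)$; this defines the $\fk$- and $\fp$-components of a form.

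We have $d=\nabla^{1,0}+\nabla^{0,1}+\theta+\bar\theta$, where $\nabla$ is the invariant metric connection, $\theta$ is the tautological $\fq^+$-valued $(1,0)$-form and $\bar\theta$ is its $\fq^-$-valued conjugate. Put
\[
D'=\nabla^{1,0}+\bar\theta,\qquad D''=\nabla^{0,1}+\theta,\qquad d^c=i(D''-D').
\]
These operators satisfy the K\"ahler identities $(D')^*=i[\Lambda,D'']$ and $(D'')^*=-i[\Lambda,D']$; see \cite[\S\S1--2]{Si}. We shall use the usual consequences. The operators $d$ and $d^c$ have the same Laplacian $\Delta=2\Delta_{D'}=2\Delta_{D''}$, which commutes with $\Lambda$. The operator $d^c$ anticommutes with $d$ and $d^*$. A form annihilated by $D'$, $D''$ and $\Lambda$ is harmonic. A form $\psi$ with no harmonic part satisfies the $L^2$ estimate
\begin{equation}\label{est}
\|\psi\|\le C(\|d\psi\|+\|d^*\psi\|).
\end{equation}
For $E=\fg$, the operators $D'$ and $D''$ are derivations of the bracket $[\alpha\otimes Y,\beta\otimes Y']=\alpha\wedge\beta\otimes[Y,Y']$, and $d^c$ is real.

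Finally we recall some facts on binary forms. Up to a scalar, the only $SU(2)$-invariant bilinear pairing of $P=\sum\binom kja_js^{k-j}t^j$ and $P'=\sum\binom kjb_js^{k-j}t^j$ is
\[
\langle P,P'\rangle=\sum_j(-1)^j\binom kja_jb_{k-j}.
\]
For a quartic $P$ put $I(P)=\frac12\langle P,P\rangle=a_0a_4-4a_1a_3+3a_2^2$. This vanishes if $P$ has a triple root. From the definition,
\begin{equation}\label{polar}
\langle\partial_sP,\partial_tP\rangle=16\,I(P).
\end{equation}

\section{General rigidity results}

\subsection{Cohomology and deformations}\label{s:coh}

The first part of the next theorem is due to Raghunathan \cite{Rag}. For the second see \cite[Theorem 1.4.1]{Kl} or \cite[Theorem 1.1 and Corollary 1.2]{KZ0}. Lattices with torsion are handled by passing to a torsion free normal subgroup and taking invariants.

\begin{thm}\label{ES}
\textup{(1)} If $E$ is an irreducible complex representation of $L$ other than the $S^mV$ and $S^mV'$, $m\ge0$, then $H^1(\Gamma,E)=0$.

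\textup{(2)} For $m\ge1$, the harmonic forms in $A^1(S^mV')$ are exactly the holomorphic sections of $S^{m+1}\Omega\otimes\cL^m$ over $X$.
\end{thm}

Our examples depend on the fact that every such section $\phi$ is closed, so we recall the reason. Modulo $S^m\cF$, the holomorphic two-form $d\phi$ equals $\theta\wedge\phi$, which vanishes because $\phi$ is symmetric. Thus $d\phi$ takes values in $S^m\cF$, where the $L$-invariant Hermitian form of $S^mV'$ is definite. By Stokes' theorem $\int_X(d\phi,d\phi)\wedge\omega^{n-2}=0$, and so $d\phi=0$.

By Theorem \ref{ES}, $\cH$ is the space of harmonic $(1,0)$-forms with values in $\fg^\bc$. The harmonic forms in $A^1(\fg)$ are the forms $\Phi=\phi+\bar\phi$ with $\phi\in\cH$.

The next lemma is a version of the theorem of Goldman and Millson \cite{GM2}. We include a proof, by the standard method, since part (2) is needed in this precise form.

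\begin{lemma}\label{cone}
Let $\mathcal C$ be the set of harmonic $\Phi\in A^1(\fg)$ such that $[\Phi,\Phi]$ is exact.
\begin{enumerate}
\item A harmonic $\Phi$ is tangent to an analytic curve in $\Hom(\Gamma,G)$ if and only if $\Phi\in\mathcal C$.
\item If all elements of $\mathcal C$ take values in $\fz$, then $\rho|_\Gamma$ is locally rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Necessity is the usual second order obstruction. Let $\Phi\in\mathcal C$ and let $\mathsf G$ be the Green operator. By the analytic implicit function theorem, the equation $\eta=t\Phi-\frac12d^*\mathsf G[\eta,\eta]$ has a solution $\eta=\sum_{k\ge1}t^k\eta_k$, convergent for small $t$ in a Sobolev norm of high order. Put $\psi_k=\sum_{i+j=k}[\eta_i,\eta_j]$.

We claim that for $k\ge2$ the form $\eta_k$ is $d^c$-exact and $d\eta_k=-\frac12\psi_k$. Assume this for smaller indices. Then $d\psi_k=0$ by the Jacobi identity. Moreover $\psi_k$ is $d^c$-exact. For $k=2$ this holds because it is $d^c$-closed with no harmonic part, and for $k\ge3$ because $d^c$ is a derivation. Hence $\psi_k=dd^*\mathsf G\psi_k$ and $d^*\mathsf G\psi_k$ is $d^c$-exact, which proves the claim. So $d+\eta$ is flat, and its holonomy gives the required curve.

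(2) Up to conjugation by an element close to the identity, a homomorphism close to $\rho|_\Gamma$ is the holonomy of a flat connection $d+\eta$, with $\eta\in A^1(\fg)$ small in a Sobolev norm of high order. By the implicit function theorem, a gauge transformation close to the identity achieves $d^*\eta=0$.

The form $\psi=d^c\eta$ has no harmonic part. It satisfies $d^*\psi=0$ and, since $d\eta=-\frac12[\eta,\eta]$, also $d\psi=[\psi,\eta]$. As $\eta$ is uniformly small, \eqref{est} gives $\psi=0$. Thus $\eta=\Phi+d^c\beta$ with $\Phi$ harmonic. Modulo $d^c$-exact forms we have $[\Phi,\Phi]\equiv[\eta,\eta]=2d^cd\beta\equiv0$. So the closed form $[\Phi,\Phi]$ has no harmonic part, and $\Phi\in\mathcal C$.

By assumption $\Phi$ takes values in $\fz$. Let $\eta^\perp$ be the component of $\eta$ in $\fz^\perp$. It has no harmonic part and $d^*\eta^\perp=0$. Since $\fz$ is a subalgebra, $|d\eta^\perp|\le C|\eta||\eta^\perp|$. By \eqref{est} again, $\eta^\perp=0$. The holonomy of $d+\eta$ is therefore of the form $\rho\chi$.
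\end{proof}

\begin{lemma}\label{limit}
Let $\rho_t$ be an analytic curve through $\rho|_\Gamma$, tangent to the harmonic form $\Phi$. Let $0\ne t_k\to0$, and let $E_k\subset\fg^\bc$ be $\Ad\rho_{t_k}(\Gamma)$-invariant subspaces converging to $E$. Then $[Y,E]\subset E$ for every value $Y$ of $\Phi$.
\end{lemma}

\begin{proof}
The space $E$ is $\Gamma$-invariant, hence $L$-invariant by Borel density. Choose an $L$-invariant complement $\tilde E$. Then $E_k$ is the graph of a map $u_k:E\to\tilde E$, and $u_k\to0$. Write $\Ad\rho_t(\gamma)=\left[\begin{smallmatrix}a_t&b_t\\c_t&e_t\end{smallmatrix}\right]$, so that $b_0=c_0=0$. Invariance of $E_k$ means that $c_t+e_tu_k=u_k(a_t+b_tu_k)$ for $t=t_k$. Therefore
\[
\dot c_0=\lim_k t_k^{-1}(u_ka_0-e_0u_k).
\]
Coboundaries form a closed subspace, so the image of $\Phi$ under the $L$-map $\fg\to\Hom(E,\fg^\bc/E)$ is exact. This image is annihilated by $D'$, $D''$ and $\Lambda$. It is thus also harmonic, and hence zero.
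\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Put $\Phi=\phi+\bar\phi$ and $\Psi=[\phi,\bar\phi]$. The decomposition of $[\Phi,\Phi]$ into types is
\[
[\Phi,\Phi]=[\phi,\phi]+2\Psi+[\bar\phi,\bar\phi].
\]
By Lemma \ref{cone}(1), we must show that this form is exact if and only if (a)--(c) hold.

Let $\tau$ act on $(p,q)$-forms by $(-1)^p\sigma$. The involution $\sigma$ commutes with $\nabla$ and anticommutes with $\theta$. So the unitary operator $\tau$ commutes with $D''$, and hence with the harmonic projection. In particular $\sigma\phi\in\cH$. Therefore $\sigma\Psi=[\sigma\phi,\overline{\sigma\phi}]$ is closed, and so are the components $\Psi_\fk$ and $\Psi_\fp$. They satisfy $\tau\Psi_\fk=-\Psi_\fk$ and $\tau\Psi_\fp=\Psi_\fp$.

Suppose that $[\Phi,\Phi]$ is exact. The form $[\phi,\phi]$ is annihilated by the derivations $D'$ and $D''$, and by $\Lambda$ because of its type. So it is harmonic, and
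\[
0=([\Phi,\Phi],[\phi,\phi])_{L^2}=\|[\phi,\phi]\|^2 .
\]
This is (a). It follows that $\Psi$ is exact, and Stokes' theorem gives (b). The harmonic parts of $\Psi_\fk$ and $\Psi_\fp$ have sum zero and lie in different eigenspaces of $\tau$. So both vanish, which gives (c).

Conversely assume (a)--(c). Then $[\Phi,\Phi]=2\Psi$. Let $\Xi$ be the harmonic part of $\Psi$. By (c) it is also the harmonic part of $\Psi_\fk$, so $\tau\Xi=-\Xi$. In other words, the $(1,1)$-part of the real form $\Xi$ takes values in $\fk$, and its $(2,0)+(0,2)$-part takes values in $\fp$. The section $\Lambda\Xi$ is harmonic, so it is a constant element of $\fz$. It vanishes by (b), because $B$ is nondegenerate on $\fz$. Thus $\Xi$ is primitive.

For a nonzero real primitive two-form $\alpha$, the form $\alpha^2\wedge\omega^{n-2}$ is negative in type $(1,1)$ and positive in type $(2,0)+(0,2)$. The Killing form is negative on $\fk$ and positive on $\fp$. Hence $B(\Xi,\Xi)\wedge\omega^{n-2}\ge0$, with equality only where $\Xi=0$. On the other hand
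\[
4\int_XB(\Xi,\Xi)\wedge\omega^{n-2}=\int_XB([\Phi,\Phi],[\Phi,\Phi])\wedge\omega^{n-2}=0,
\]
by the invariance of $B$ and the Jacobi identity $[\Phi,[\Phi,\Phi]]=0$. So $\Xi=0$ and $[\Phi,\Phi]$ is exact.

If $W\subset\fk^\bc$ or $W\subset\fp^\bc$, then $[W,\overline W]\subset\fk^\bc$ and $\Psi_\fp=0$.

If all solutions lie in $\cH_0$, local rigidity follows from Lemma \ref{cone}(2). Conversely, let $\rho|_\Gamma$ be locally rigid, let $\phi$ be a solution, and let $\rho_t$ be tangent to $\Phi$. Then $\rho_{t_k}=g_k(\rho\chi_k)g_k^{-1}$ with $0\neq t_k\to0$ and $g_k\to1$. Apply Lemma \ref{limit} to $E_k=\Ad(g_k)\fl^\bc$. It shows that $\Phi$ takes values in the normalizer $\fl+\fz$ of $\fl$. Since $H^1(\Gamma,\fl)=0$, we get $\phi\in\cH_0$.
\end{proof}

\subsection{Proof of Theorem \ref{alg}}

We need one more lemma.

\begin{lemma}\label{power}
Let $m\ge1$. If $\phi\in H^0(X,S^{m+1}\Omega\otimes\cL^m)$ is a power of a linear form at every point, then $\phi=0$.
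\end{lemma}

\begin{proof}
Suppose that $\phi(z_0)\ne0$. Near $z_0$ the closed form $\phi$ is the differential of a holomorphic map into $S^mV'$ of constant rank one. So there are a holomorphic submersion $s$ to a disc, with $s(z_0)=0$, and a holomorphic curve $k_s$ in $V'\setminus\{0\}$ such that
\[
\phi=ds\otimes k_s^m,\qquad k_{s(z)}(z)=0 .
\]
Put $k=k_0$ and $\dot k=\partial_sk_s|_{s=0}$. The set $s=0$ is an open piece of the hyperplane section $P=\bb\cap\{k=0\}$. Differentiating the second equation gives $\dot k(z)\,ds=-dk$ at the points of this set, and hence
\[
\dot k(z)\,\phi(z)=-dk\otimes k^m .
\]
By analytic continuation this holds at all points of $P$. Along $P$ the invariant norm of $k\in\cF_z$ is constant, and that of $dk$ is a constant times $(1-|z|^2)^{1/2}$. Thus there is $c>0$ such that
\begin{equation}\label{decay}
|\dot k(v)|\cdot|\phi|(\bc v)=c\qquad\text{for all }v\in\ker k\text{ with }(v,v)=-1 .
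\end{equation}

Fix such a $v$. The Lie algebra $\fsu(\ker k)\cong\fsu(n-1,1)$ contains an element sending $v$ to $iv$, and it is spanned by its nilpotent elements. So it contains a nilpotent $Y$ with $\dot k(Yv)\ne0$. Then $\dot k(e^{rY}v)$ is a nonconstant polynomial in $r$. By \eqref{decay}, the continuous function $|\phi|$ on $\Gamma\backslash L$ is positive along an orbit of a unipotent flow and tends to zero along it. This is impossible: by Ratner's theorem \cite{Rat} every such orbit is equidistributed in its closure, and in particular recurrent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Let $\phi$ satisfy (a) and (b). After moving a given point to the origin we can write $\phi=\sum_adz_a\otimes Y_a$ there, with $Y_a\in W$. The integrand in (b) is a fixed nonzero multiple of $\sum_ah_Z(Y_a)\,\omega^n$. Since $h_Z\ge0$, all $Y_a$ lie in its null space. So $\phi\in\sum_mH^0(X,S^{m+1}\Omega\otimes\cL^m)\otimes N_m$. By (a) the $Y_a$ commute. By hypothesis, each coordinate of $\phi$ with $m\ge1$ is then a power of a linear form at every point, and it vanishes by Lemma \ref{power}. Hence $\phi\in\cH_0$, and Theorem \ref{main} applies.

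Now suppose only that $h_Z>0$ on $\sum_{m\ge1}W_m$. If $b_1(\Gamma)=0$, then $\cH_0=0$ and (b) gives $\phi=0$ as above. If $Z_G(L)$ is compact, we average $Z$ over this group. Positivity is preserved, and $Z$ becomes central in $\fz$, so $h_Z=0$ on $W_0$. The $W_m$ are mutually orthogonal, as $T_0$ has distinct eigenvalues on them. The first part now applies with $N_m=0$ for $m\ge1$.
\end{proof}

\subsection{Proof of Theorems \ref{rigid} and \ref{flex}}

Theorem \ref{rigid} is obtained by combining Theorem \ref{alg} with Lemmas \ref{hol} and \ref{g2} below.

For Theorem \ref{flex}, take the lattice of Lemma \ref{diff} and the form $\phi$ of Lemma \ref{f4}. Theorem \ref{main} gives an analytic curve $\rho_t$ tangent to $\phi+\bar\phi$. In $F_{4(-20)}$ the representation $\rho|_\Gamma$ is convex cocompact. In $SO(4,4)$ it is Anosov with respect to the stabilizer of an isotropic line, because the highest restricted root of $L$ has multiplicity one. Both properties are open and imply discreteness and finite kernel \cite{GW}. So $\rho_t$ is discrete and faithful for small $t$.

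Suppose that $\Ad\rho_{t_k}$ were reducible on $\fg^\bc$ for a sequence $0\ne t_k\to0$. Passing to a subsequence, Lemma \ref{limit} would give a proper nonzero subspace stable under the values of $\phi$ and $\bar\phi$. These values generate $\fg^\bc$, so this subspace would be an ideal of a simple Lie algebra, which is absurd. Hence $\Ad\rho_t$ is irreducible for small $t\ne0$. The Lie algebra of the Zariski closure of $\rho_t(\Gamma)$ is invariant and nonzero, so it equals $\fg$. \qed

\section{Embeddings of the unit ball in classical and exceptional symmetric spaces}

\subsection{Holomorphic embeddings}

Let $G$ be of Hermitian type, and let $H_0$ be the central element of $\fk$ acting by $\pm i$ on $\fp^\pm$. The embedding is holomorphic when $\fq^\pm\subset\fp^\pm$. In that case $Z=H_0-T_0$ commutes with $\fq$, so $Z\in\fz\cap\fk$.

Let $m\ge1$. The space $W_m$ is stable under $\ad H_0$, whose eigenspaces are $h_Z$-orthogonal. Let $0\ne Y\in W_m$ have eigenvalue $i\epsilon$, with $\epsilon\in\{-1,0,1\}$. Then
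\[
h_Z(Y)=iB([Z,Y],\bar Y)=-\Big(\epsilon+\frac m{n+1}\Big)B(Y,\bar Y).
\]
Since $(\ad\fq^+)^mY\ne0$, we have $\epsilon+m\le1$. If $\epsilon=0$, then $Y\in\fk^\bc$ and $B(Y,\bar Y)<0$. If $\epsilon=-1$, then $Y\in\fp^\bc$, $B(Y,\bar Y)>0$ and $m\le2<n+1$. In both cases $h_Z(Y)>0$. We have proved:

\begin{lemma}\label{hol}
For every holomorphic embedding, $h_{H_0-T_0}$ is positive definite on $\sum_{m\ge1}W_m$.
\end{lemma}

\subsection{The homomorphisms into $G_2$ and $SO(2n+3,\bc)$}

For $n=2$ and for $n\ge3$ respectively, there are the standard decompositions
\begin{align*}
\fg_2(\bc)&=\fsl(V)+V'+\wedge^2V',\\
\mathfrak{so}(2n+3,\bc)&=\fsl(V)+\bc+V'+V+\wedge^2V'+\wedge^2V .
\end{align*}
In both, the bracket of two elements of $V'$ is a nonzero multiple of their exterior product. Also $V'$ occurs once, and no $S^mV'$ with $m\ge2$ occurs.

Let $\xi=\xi_0+\xi_1$, where $\xi_0$ takes values in the centralizer and $\xi_1\in S^2V_1'$. The $\wedge^2V'$-component of $[\xi(v),\xi(w)]$ is a nonzero multiple of $\xi_1(v)\wedge\xi_1(w)$. If $\xi$ has abelian image, the quadratic form $\xi_1$ therefore has rank at most one, and is a square. This deals with $G_{2(2)}$. When $G$ is complex, $\fg^\bc$ is the sum of two commuting copies of the algebra above, and the argument applies to each copy.

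\begin{lemma}\label{g2}
In cases \textup{(ii)} and \textup{(iii)} of Theorem \ref{rigid}, the hypotheses of Theorem \ref{alg} hold with $Z=0$.
\end{lemma}

Here no $h_Z$ is definite on $W_1$. For $G_{2(2)}$ we have $\fz=0$, and for a complex group $[Y,\bar Y]=0$ whenever $Y$ lies in one of the two copies.

\subsection{Symmetric differentials on a Deligne--Mostow surface}\label{s:DM}

From now on $n=2$. We use the following theorem of Deligne and Mostow \cite[\S\S10--11]{DM}. Let $\mu_1,\dots,\mu_5\in(0,1)$ have sum $2$, with no partial sum equal to $1$. Assume that $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ is an integer whenever $i\neq j$ and $\mu_i+\mu_j<1$. Let $\cM_\mu$ be the moduli space of five ordered points on $\bp^1$, in which a set of points may coincide if its total weight is less than $1$. Then $\cM_\mu=\Gamma_\mu\backslash\bb$ for a uniform lattice $\Gamma_\mu\subset L$. The quotient map is unramified over configurations of distinct points. It has ramification index $k_{ij}$ along the divisor where the points $i$ and $j$ coincide.

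Take $\mu=\frac1{12}(3,3,3,5,10)$. The fifth point can meet no other, and the first four cannot all meet. Placing the points at $(y_1,y_2,y_3,0,\infty)$ identifies $\cM_\mu$ with $\bp^2$. The ramification index is $3$ along the lines $y_j=0$ and $2$ along the lines $y_i=y_j$.

Lift the quotient map to three holomorphic functions $y_j$ on $\bb$ with no common zero. Their divisors are divisible by $3$, so $y_j=x_j^3$ with $x_j$ holomorphic. The group $\Gamma_\mu$ multiplies the ratios $x_i/x_j$ by cube roots of unity. For a suitable torsion free subgroup $\Gamma$ of finite index we thus obtain a finite map
\[
f=[x_1:x_2:x_3]:X\longrightarrow\bp^2 .
\]
It has ramification index $2$ along all curves over the nine lines
\[
\delta:=(x_1^3-x_2^3)(x_2^3-x_3^3)(x_3^3-x_1^3)=0,
\]
and ramifies along no other curve. (Ball quotients branched over this arrangement go back to Hirzebruch \cite{Hi}.) If $R$ is the ramification divisor, then $K_X=f^*\cO(-3)\otimes\cO(R)$ and $\cO(2R)=f^*\cO(9)$. Hence $\cL^{-6}=K_X^2=f^*\cO(3)$, and $\cL^2\otimes f^*\cO(1)$ is a torsion line bundle. After passing to a further subgroup of finite index, we may assume that
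\begin{equation}\label{L2}
\cL^2=f^*\cO(-1).
\end{equation}

Let $p_1=x_2dx_3-x_3dx_2$, and define $p_2,p_3$ cyclically. These are sections of $\Omega_{\bp^2}(2)$. Therefore
\begin{equation}\label{Q}
Q=\frac{x_1p_1(p_2^3-p_3^3)+x_2p_2(p_3^3-p_1^3)+x_3p_3(p_1^3-p_2^3)}{\delta}
\end{equation}
is a meromorphic section of $S^4\Omega_{\bp^2}$, holomorphic off the nine lines. Its numerator is the classical equation of the web dual to the Hesse pencil of cubics. We need two properties of $Q$.

First, $I(Q)=0$. To see this put $u_j=x_jp_j$. Then $u_1+u_2+u_3=0$, and any two of the $u_j$ are independent where $x_1x_2x_3\ne0$. Collecting terms gives
\[
\delta Q=\sum_jx_j^{-3}q_j,\qquad q_1=u_1^3(u_3-u_2)=u_1^2(u_2^2-u_3^2),
\]
with $q_2,q_3$ defined cyclically. The second expression for $q_1$ shows that $q_1+q_2+q_3=0$, so the $q_j$ span a plane. The first shows that each $q_j$ has a triple root. So the quadratic form $I$ vanishes on three distinct lines of this plane, and hence on the whole plane.

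Second, we determine the poles. By cyclic symmetry it suffices to work near a general point of a line $x_1=\zeta x_2$, $\zeta^3=1$. We use the local equation $\ell=\log(x_1/\zeta x_2)$, for which $u_3=-x_1x_2x_3\,d\ell$. We have
\[
\delta Q=(x_3^{-3}-x_1^{-3})\,u_3^3(u_2-u_1)+(x_2^{-3}-x_1^{-3})\,q_2,
\]
and the last coefficient vanishes on the line. Therefore
\begin{equation}\label{pole}
Q=\ell^{-1}(d\ell)^3\beta+Q_0,
\end{equation}
where $Q_0$ and the one-form $\beta$ are holomorphic and $\beta\wedge d\ell\ne0$. In particular $Q$ is not a fourth power at a general point.

Let $\iota_jQ$ be the contraction of $Q$ with $\partial/\partial x_j\in H^0(\bp^2,T(-1))$, and put
\[
\phi_j=f^*(\iota_jQ),\qquad j=1,2,3 .
\]
By \eqref{L2} these are meromorphic sections of $S^3\Omega\otimes\cL^2$ on $X$. By \eqref{pole}, the polar part of $\iota_jQ$ is $\ell^{-1}(d\ell)^2$ times a holomorphic one-form. Near a general point of $R$ we have $\ell=w^2$, and so $\ell^{-1}(d\ell)^2=4(dw)^2$. Thus the $\phi_j$ have no polar divisor, and are holomorphic.

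By \eqref{polar} and $I(Q)=0$ we have $\langle\phi_i,\phi_j\rangle=0$. At a general point the derivatives of $Q$ span a plane, since $Q$ is not a fourth power. So the only linear relation among the $\phi_j$ at such a point is the Euler relation $\sum x_j\phi_j=0$. This relation varies with the point, so the $\phi_j$ are linearly independent over $\bc$.

The Euler relation also shows that
\[
\psi:=\frac{\phi_2\wedge\phi_3}{x_1}=\frac{\phi_3\wedge\phi_1}{x_2}=\frac{\phi_1\wedge\phi_2}{x_3},
\]
where the exterior product is taken in the rank four bundle $S^3\Omega$. The sections $x_j$ of $\cL^{-2}$ have no common zero. Hence $\psi$ is a nonzero holomorphic section of
\[
\wedge^2(S^3\Omega)\otimes\cL^6=\big((S^4\Omega\otimes K_X)\oplus K_X^3\big)\otimes\cL^6 .
\]
The projection to the second summand is the pairing $\langle\cdot,\cdot\rangle$, so it kills $\psi$. As $K_X=\cL^{-3}$, we find that $\psi$ is a section of $S^4\Omega\otimes\cL^3$. The exterior square is a nondegenerate invariant quadratic form on $\wedge^2S^3\bc^2$, so it restricts to a nonzero multiple of $I$ on $S^4\bc^2$. Since $\psi$ is decomposable, $I(\psi)=0$. We have proved:

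\begin{lemma}\label{diff}
There is a torsion free uniform lattice $\Gamma\subset SU(2,1)$ such that
\begin{enumerate}
\item $H^0(X,S^3\Omega\otimes\cL^2)$ has a three dimensional subspace on which the pointwise pairing $\langle\cdot,\cdot\rangle$ vanishes identically;
\item $H^0(X,S^4\Omega\otimes\cL^3)$ contains a nonzero $\psi$ with $\langle\psi,\psi\rangle=0$.
\end{enumerate}
\end{lemma}

\subsection{The homomorphisms of $SU(2,1)$ into $F_{4(-20)}$ and $SO(4,4)$}

Under its subalgebra of type $A_2+A_2$, the complex Lie algebra of type $F_4$ decomposes as
\[
\fg^\bc=\fsl(V)+\fsl(U)+S^2V'\otimes U+S^2V\otimes U',\qquad U=\bc^3 .
\]
The element $\diag(-1,-1,1)$ of the first factor defines an involution of the compact form, whose $(-1)$-eigenspace has dimension $4+6+6=16$. The dual real form is therefore $\fg=\mathfrak f_{4(-20)}$. It contains $\fl=\fsu(2,1)$ with centralizer $\fz=\fsu(3)$, and its conjugation exchanges the last two summands. This is the totally geodesic embedding of the complex hyperbolic plane in the octonionic one considered in \cite[Remark 4.4]{KZ}. We have
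\[
W=\fz^\bc+W_2\subset\fk^\bc,\qquad W_2=S^2V_1'\otimes U,
\]
so condition (c) is automatic.

Choose an $L^2$-orthonormal basis $\varphi_1,\varphi_2,\varphi_3$ of the subspace in Lemma \ref{diff}(1), and an orthonormal basis $\varepsilon_1,\varepsilon_2,\varepsilon_3$ of $U$. Put
\[
\phi=\sum_j\varphi_j\otimes\varepsilon_j\in\cH_2 .
\]
The element $T_0$ acts on $[W_2,W_2]$ by $-4i/3$. The corresponding eigenspace of $\fg^\bc$ is $e_3^2\otimes U'$. The subgroup $SU(2)\subset M$ acts trivially on this space, and also on $(2,0)$-forms. So at each point $[\varphi_i\otimes\varepsilon_i,\varphi_j\otimes\varepsilon_j]$ is an $SU(2)$-invariant bilinear function of the binary cubics $\varphi_i$ and $\varphi_j$. It is therefore a multiple of $\langle\varphi_i,\varphi_j\rangle=0$. This proves (a).

By Schur's lemma, the Hermitian form $B(Y,\overline{Y'})$ on $S^2V'\otimes U$ is a multiple of the product of the invariant Hermitian forms of the two factors. For $Z\in\fsu(3)$ we have $B(Z,[\phi,\bar\phi])=B([Z,\phi],\bar\phi)$. So the integral in (b) is a multiple of
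\[
\sum_{i,j}(Z\varepsilon_i,\varepsilon_j)\,(\varphi_i,\varphi_j)_{L^2}=\tr Z=0 .
\]

Next let $G=SO(4,4)$ be the special orthogonal group of the Killing form of $\fl$, and let $\rho=\Ad$. Then
\[
\fg^\bc=\wedge^2\fsl(V)=\fsl(V)+S^3V'+S^3V .
\]
Here $\fz=0$, so (b) is empty. The Cartan involution is $\exp(\pi\ad T_0)$, and $T_0$ acts by $-i$ on $W=S^3V_1'$. Hence $W\subset\fp^\bc$, and (c) is automatic. Take $\phi=\psi\in\cH_3$ from Lemma \ref{diff}(2). The space $[W,W]$ lies in the $(-2i)$-eigenspace of $T_0$, which is the line $\bc e_3^3$. As before, $[\phi,\phi]$ is a multiple of $\langle\psi,\psi\rangle=0$, and (a) holds.

In both cases the values of $\phi$ on $\bb$ span a $\Gamma$-invariant, and hence $L$-invariant, subspace. In the first case it is all of $S^2V'\otimes U$, because the $\varphi_j$ are linearly independent. In the second it is $S^3V'$. So the values of $\phi$ and $\bar\phi$ span an invariant complement of $(\fl+\fz)^\bc$. The subalgebra they generate is then a nonzero ideal. This gives:

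\begin{lemma}\label{f4}
Let $\Gamma$ be the lattice of Lemma \ref{diff}, and let $G=F_{4(-20)}$ or $SO(4,4)$. Then there is a solution $\phi$ of \textup{(a)--(c)} such that the values of $\phi$ and $\bar\phi$ generate $\fg^\bc$.
\end{lemma}

\subsection{The standard homomorphism of $SU(2,1)$ into $SU(8,2)$}

We now show that the term $m=0$ in Theorem \ref{alg} cannot be ignored. Take $\mu=\frac15(2,2,2,2,2)$ in \S\ref{s:DM}. Then $\cM_\mu$ is the blow-up of $\bp^1\times\bp^1$, with coordinates $(x,y)$, at $(0,0)$, $(1,1)$ and $(\infty,\infty)$. The ramification index is $5$ along each of the ten boundary curves. Consider on $\bb$ the expression
\[
v=\frac{(x-y)^{4/15}}{(x(x-1)y(y-1))^{8/15}}\cdot dx\,dy\cdot(dx\wedge dy)^{-1/3},
\]
where $dx\,dy$ is the symmetric product. Along the curves of $\bb$ over the boundary, its three factors have the following orders (the curves $y=\text{const}$ are symmetric):
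\[
\begin{array}{l|ccc|c}
\text{curve}&&&&\text{sum}\\ \hline
x=0,\ x=1&-8/3&4&-4/3&0\\
x=\infty&4&-6&2&0\\
x=y&4/3&0&-4/3&0\\
\text{over }(0,0),\ (1,1)&-4&8&-3&1\\
\text{over }(\infty,\infty)&28/3&-12&11/3&1
\end{array}
\]
The sums are nonnegative integers and $\bb$ is simply connected. So $v$ is a holomorphic section of $S^2\Omega\otimes\cL$ on $\bb$, and $\Gamma_\mu$ multiplies it by fifteenth roots of unity. On a normal subgroup $\Gamma$ of finite index, $\bar v$ is a nonzero harmonic $V$-valued form. The closed real two-form $i(\bar v,\bar v)$ is $\Gamma_\mu$-invariant, so its class comes from $H^2(\cM_\mu,\br)$.

Forgetting one of the five points gives five maps $t_j:\cM_\mu\to\bp^1$. Their fibre classes $c_j$ satisfy $c_j^2=0$ and $c_ic_j=1$ for $i\ne j$. So they form a basis of the five dimensional space $H^2(\cM_\mu,\br)$. The fibres over $0,1,\infty$ consist of boundary curves, so $t_j$ and $1-t_j$ have meromorphic fifth roots on $\bb$. After shrinking $\Gamma$, each $t_j:X\to\bp^1$ therefore factors through the Fermat quintic curve. Pulling back a holomorphic or antiholomorphic one-form from this curve, we can represent any real multiple of $c_j$ by $i\alpha_j\wedge\bar\alpha_j$ with $\alpha_j$ closed. Choose the $\alpha_j$ so that
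\begin{equation}\label{heis}
i(\bar v,\bar v)+\sum_{j=1}^5i\alpha_j\wedge\bar\alpha_j\quad\text{is exact on }X.
\end{equation}

Write $\bc^{8,2}=\bc e+(V+\bc^5)+\bc e'$, where $e,e'$ are isotropic and orthogonal to $V+\bc^5$. The nilradical of the stabilizer of $\bc e$ is the Heisenberg algebra $(V+\bc^5)+\br$, whose bracket is the imaginary part of the Hermitian form. Let $\Phi=(\bar v,\alpha_1,\dots,\alpha_5)$. By \eqref{heis} we have $[\Phi,\Phi]=-2d\beta$, where $\beta$ takes values in the centre $\br$. So $d+t\Phi+t^2\beta$ is flat. Let $\rho_t$ be its holonomy.

The composition factors of $\rho_t$ on $\bc^{8,2}$ are $V$ and seven trivial ones. If $\rho_t$ were conjugate to some $\rho\chi$, then $V$ would be a direct summand of $\bc^{8,2}$, and hence of every quotient in which it occurs. But for $t\ne0$ the quotient by $\bc e+\bc^5$ is the nonsplit extension of $\bc$ by $V$ defined by $t\bar v$. Together with Lemma \ref{hol} this proves:

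\begin{prop}\label{su82}
For the standard embedding $SU(2,1)\subset SU(8,2)$ there is $Z\in\fz\cap\fk$ with $h_Z>0$ on $\sum_{m\ge1}W_m$. Nevertheless, for some uniform lattice $\Gamma$, the inclusion is a limit of homomorphisms which are not conjugate to any $\rho\chi$.
\end{prop}

Unlike the deformations in Theorem \ref{flex}, these ones are not semisimple, and they do not move the corresponding point of the character variety.

\begin{rem}
For $G=F_{4(-20)}$ and small $t\ne0$, Corlette's harmonic map \cite{Co} from $X$ to $\rho_t(\Gamma)\backslash G/K$ is a homotopy equivalence, so it has rank four somewhere. By Zariski density it does not factor through a totally geodesic complex hyperbolic surface. As we recall it, the classification of harmonic maps by Carlson and Hern\'andez \cite{CH} is sometimes quoted as giving such a factorization whenever the rank exceeds two. We have not been able to check the hypotheses in the original, but the statement cannot hold for these noncompact targets.
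\end{rem}

\begin{rem}
We do not know which uniform lattices of $SU(2,1)$ have a finite index subgroup carrying differentials as in Lemma \ref{diff}. Nor do we know whether Theorem \ref{flex} has an analogue for $n\ge3$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BK} J. Beyrer and F. Kassel, \emph{$\mathbb H^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. \textbf{35} (2025), 1223--1312.

\bibitem{CH} J. Carlson and L. Hern\'andez, \emph{Harmonic maps from compact K\"ahler manifolds to exceptional hyperbolic spaces}, J. Geom. Anal. \textbf{1} (1991), 339--357.

\bibitem{CM} P.-E. Chaput and J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices in exceptional Hermitian Lie groups}, arXiv:1703.08495.

\bibitem{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988), 361--382.

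\bibitem{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem{GM1} W. Goldman and J. Millson, \emph{Local rigidity of discrete groups acting on complex hyperbolic space}, Invent. Math. \textbf{88} (1987), 495--520.

\bibitem{GM2} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988), 43--96.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. \textbf{190} (2012), 357--438.

\bibitem{Hi} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in Arithmetic and Geometry, Vol. II, Progr. Math. \textbf{36}, Birkh\"auser, 1983, 113--140.

\bibitem{KKP} I. Kim, B. Klingler and P. Pansu, \emph{Local quaternionic rigidity for complex hyperbolic lattices}, J. Inst. Math. Jussieu \textbf{11} (2012), 133--159.

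\bibitem{KZ0} I. Kim and G. Zhang, \emph{Eichler--Shimura isomorphism for complex hyperbolic lattices}, arXiv:1303.0074.

\bibitem{KZ} I. Kim and G. Zhang, \emph{Local rigidity of complex hyperbolic lattices in semisimple Lie groups}, Math. Proc. Cambridge Philos. Soc.; arXiv:1508.05459.

\bibitem{Kl} B. Klingler, \emph{Local rigidity for complex hyperbolic lattices and Hodge theory}, Invent. Math. \textbf{184} (2011), 455--498.

\bibitem{KM} V. Koziarz and J. Maubon, \emph{Maximal representations of uniform complex hyperbolic lattices}, Ann. of Math. \textbf{185} (2017), 493--540.

\bibitem{Po} M. B. Pozzetti, \emph{Maximal representations of complex hyperbolic lattices into $SU(m,n)$}, Geom. Funct. Anal. \textbf{25} (2015), 1290--1332.

\bibitem{Rag} M. S. Raghunathan, \emph{On the first cohomology of discrete subgroups of semi-simple Lie groups}, Amer. J. Math. \textbf{87} (1965), 103--139.

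\bibitem{Rat} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem{Weil} A. Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. \textbf{75} (1962), 578--602.

\end{thebibliography}

\end{document}
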